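\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\par\noindent{\bfseries Proof ---}}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\title{\bf An exponential gain from rotations\\ in packings of regular simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The densest known packings of regular tetrahedra fill more than twice as much space as any packing by translates. In high dimensions no comparable advantage has been established: the best lower bound for the regular $n$-simplex, with or without rotations, is $4^{-n+o(n)}$, and its exponential order goes back to Rogers and Shephard in 1957. We improve this bound exponentially, showing that congruent regular simplices pack $\R^n$ with density at least $(2/5)^n$ for all large $n$. The construction scatters clusters of $2^n$ mirror images of one simplex and removes one member of every intersecting pair by a rule adapted to the shape of the cluster. We also show, using the quantile loss function, that translates cannot exceed density $e^{-n+o(n)}$. Hence the ratio of the congruent to the translative packing density tends to infinity exponentially fast, and every nearly optimal packing uses exponentially many orientations.
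\end{abstract}

\section{Introduction}

How densely space can be filled with congruent regular tetrahedra is part of Hilbert's eighteenth problem. For its history see Lagarias and Zong \cite{LZ}. A striking feature of the problem is the role of rotations. The best lattice packing has density $18/49$ (Hoylman \cite{H}), and no packing by translates reaches $0.375$ (Dostert \textit{et al.} \cite{DGOV}). Once rotations are allowed much higher densities occur, as shown by Conway and Torquato \cite{CT}, Kallus \textit{et al.} \cite{KEG} and Chen \textit{et al.} \cite{CEG}, who reach $4000/4671>0.856$. The last two constructions glue tetrahedra in pairs and then pack the pairs.

Much less is known about the regular simplex $S_n$ in $\R^n$. Let $\delta^c(S_n)$ and $\delta^t(S_n)$ be its packing densities by congruent copies and by translates. The work of Rogers and Shephard \cite{RS} on difference bodies gives
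\begin{equation}\label{eq:RS}
2\binom{2n}{n}^{-1}\le\delta^t(S_n)\le2^n\binom{2n}{n}^{-1},
\end{equation}
so that $\delta^t(S_n)$ lies between $4^{-n+o(n)}$ and $2^{-n+o(n)}$. The lower bound gains a factor of order $n$ from a theorem of Schmidt \cite{Schm} and a further logarithm from Schildkraut \cite{Schi}. See also Kova\v{c}evi\'c and Tan \cite{KT} for the connection with Sidon sets, and Fejes T\'oth \cite{FT} for a survey. To our knowledge, the only lower bounds available for $\delta^c(S_n)$ in high dimensions are those inherited from translates. The known upper bounds for $\delta^c(S_n)$ are very close to one: see Gravel \textit{et al.} \cite{GEK} for $n=3$ and the recent preprint \cite{PD} for $n\ge4$.

These estimates leave open whether $\delta^c(S_n)$ tends to zero, and whether $\delta^c(S_n)/\delta^t(S_n)$ tends to infinity. We attribute both questions, from memory, to Lagarias and Zong \cite{LZ}. In this paper we settle the second one. We prove that, for every $n\ge108$,
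\begin{equation}\label{eq:main}
\delta^c(S_n)\ge\frac{1}{6n^6}\left(\frac25\right)^n,
\qquad
\delta^t(S_n)\le25(n+2)^2e^{-n}.
\end{equation}
Since $2/5>1/e$, the ratio exceeds $1.087^n$ for all large $n$.

The first inequality is the main result. We place $S_n$ in the positive orthant, so that its $2^n$ images under changes of sign form a cluster without overlaps. Because the dihedral angle of $S_n$ is slightly smaller than $\pi/2$, the simplices of the cluster must drift apart as one moves towards some of their vertices. We make most of this drift depend on a single linear function, the height. We then scatter the clusters at random and thin them, in the manner of the hard-core processes of Mat\'ern \cite{M}. The new point is the thinning rule. When two simplices meet, we discard the one on which the common point lies higher, and we keep the rest of its cluster. The volume that this rule forbids is controlled by a piecewise linear loss, and exponentiating the loss reduces the estimate to the normalising constant of a one-dimensional density of Laplace type.

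The second inequality follows the local counting method of Blichfeldt \cite{Bl}, known in coding theory through the bounds of Plotkin and Elias (see Berlekamp \cite{Be}, who treats the Lee metric). We carry it out with the quantile loss of Koenker and Bassett \cite{KB}, integrated over the quantile level as in Gneiting and Ranjan \cite{GR}. Some improvement of \eqref{eq:RS} is needed for the comparison. The insphere argument used for cross-polytopes by Fejes T\'oth \textit{et al.} \cite{FFV}, applied to the difference body of $S_n$, only lowers the base to about $0.434$.

Section \ref{sec:rep} fixes the definitions and two representations of the simplex. Section \ref{sec:fixed} treats packings with a fixed orientation, and Section \ref{sec:varying} constructs the packings with varying orientation. Section \ref{sec:comp} compares the two, and Section \ref{sec:concl} concludes. The numerical constants are checked in Appendix \ref{app}.

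\section{Packing densities and simplex representations}\label{sec:rep}

A packing is a family of convex bodies with pairwise disjoint interiors. Its density is the upper limit, as $R\to\infty$, of the proportion of $[-R,R]^n$ that it covers. The quantities $\delta^c(K)$ and $\delta^t(K)$ are the suprema of the densities of packings by congruent copies and by translates of $K$. The first is invariant under similarities and the second under all invertible affine maps. Since $S_n$ has a mirror symmetry, every congruent copy of it is obtained by a rotation and a translation.

We write $|x|_1=\sum_i|x_i|$, $e_i$ for the coordinate vectors, and $\one_d$ for the vector of ones in $\R^d$. For $\sigma\in\{\pm1\}^d$ we put $\sigma x=(\sigma_1x_1,\dots,\sigma_dx_d)$.

For translates we may replace $S_n$ by
\[
T_a=\{x\in\R^n_+:|x|_1\le a\},\qquad\vol T_a=a^n/n!.
\]

\begin{lemma}\label{lem:sep}
If $T_a+p$ and $T_a+q$ have disjoint interiors, then
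\[
|p-q|_1+|\one_n\cdot(p-q)|\ge2a.
\]
\end{lemma}

\begin{proof}
Let $z$ be the coordinatewise maximum of $p$ and $q$. The vectors $z-p$ and $z-q$ are nonnegative, with coordinate sums $\frac12\{|p-q|_1\mp\one_n\cdot(p-q)\}$. If both sums were smaller than $a$, then $z+\varepsilon\one_n$ would be interior to both simplices for small $\varepsilon>0$.
\end{proof}

For congruent copies we need a particular position of the regular simplex. Let $n\ge108$ and set
\begin{gather*}
m=\lfloor n/36\rfloor,\qquad k=n-m,\qquad
\theta=1+\sqrt{\frac{n+1}{m+1}},\\
\lambda=\frac{\theta}{k},\qquad
\mu=\frac{1+\sqrt{m+1}}{m},\qquad
c=\frac{1+\mu}{m+1}.
\end{gather*}
Since $n+1\le36(m+1)$, $m\ge3$ and $k\ge105$, we have $\theta\le7$ and $\lambda,\mu,c\in(0,1]$. In $\R^n=\R^k\times\R^m$, let $S$ be the convex hull of the $n+1$ points
\begin{align*}
a_i&=(e_i,\;c\one_m),&&i=1,\dots,k,\\
b_j&=(\lambda\one_k,\;e_j),&&j=1,\dots,m,\\
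b_0&=(\lambda\one_k,\;\mu\one_m).
\end{align*}
The \emph{height} $\beta(p)\in[0,1]$ of a point $p\in S$ is the sum of its barycentric coordinates at $b_0,\dots,b_m$.

\begin{lemma}\label{lem:rep}
The set $S$ is a regular simplex of edge $\sqrt2$ and volume $\sqrt{n+1}/n!$, and it is contained in $[0,1]^n$. Every $p\in S$ of height $\beta$ can be written as
\begin{equation}\label{eq:rep}
p=(x+\lambda\beta\one_k,\;y+\eta\one_m),
\end{equation}
with $x\in\R^k_+$, $y\in\R^m_+$, $|x|_1=1-\beta$, $|y|_1\le\beta$ and $\eta\in[0,1]$.
\end{lemma}

\begin{proof}
Since $m\mu^2-2\mu=1$, the points $e_1,\dots,e_m,\mu\one_m$ span a regular simplex of edge $\sqrt2$ in $\R^m$. Its centroid is $c\one_m$ and its squared circumradius is $m/(m+1)$. Moreover,
\[
|e_i-\lambda\one_k|^2=1-2\lambda+k\lambda^2
=1+\frac{(\theta-1)^2-1}{k}=1+\frac1{m+1}.
\]
Hence $|a_i-b_j|^2=2$ for all $i$ and $j$, and all edges of $S$ have length $\sqrt2$. The volume is that of any regular simplex with this edge, and all vertices lie in $[0,1]^n$. Finally, if $p=\sum_{i=1}^kx_ia_i+\sum_{j=0}^my_jb_j$ is a convex combination, then \eqref{eq:rep} holds with $y=(y_1,\dots,y_m)$ and $\eta=c(1-\beta)+\mu y_0$.
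\end{proof}

\section{Fixed orientation model}\label{sec:fixed}

We bound the density of a packing by translates by finding a large region that can hold only a few translation vectors. Let
\[
\psi(u)=2\log\{2\cosh(u/2)\},\qquad\Psi(y)=\sum_{i=1}^n\psi(y_i).
\]
The function $\psi$ is even and convex, $\psi(u)\ge|u|$, and $e^{-\psi}$ is the density of the logistic distribution function $F(u)=1/(1+e^{-u})$. The region is
\[
\Omega=\{y\in\R^n:\Psi(y)\le2n+1,\ |\one_n\cdot y|\le1\}.
\]

\subsection{Computations}

The first lemma bounds mutual distances in terms of $\psi$. It uses the fact that the weights which certify a sample quantile are balanced, so that the value of the quantile itself cancels.

\begin{lemma}\label{lem:check}
For all real numbers $u_1,\dots,u_N$,
\[
\frac1N\sum_{r<s}|u_r-u_s|\le\sum_{r=1}^N\{\psi(u_r)-1\}.
\]
\end{lemma}

\begin{proof}
For $\tau\in(0,1)$, let $\rho_\tau(u)=\max\{\tau u,(\tau-1)u\}$ be the quantile loss and let $q_\tau=F^{-1}(\tau)=\log\{\tau/(1-\tau)\}$. Then
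\begin{equation}\label{eq:crps}
2\int_0^1\rho_\tau(u-q_\tau)\,d\tau=\psi(u)-1.
\end{equation}
Indeed, both sides have derivative $2F(u)-1$, and at $u=0$ the left side equals
\[
4\int_0^{1/2}\tau\log\frac{1-\tau}{\tau}\,d\tau
=2\int_0^{1/2}\frac{\tau}{1-\tau}\,d\tau=2\log2-1.
\]

Assume that $u_1\le\dots\le u_N$, and put $\alpha_r(\tau)=\min\{1,\max\{0,N\tau-r+1\}\}$. These weights lie in $[0,1]$ and add up to $N\tau$. Therefore
\[
\sum_r\rho_\tau(u_r-q_\tau)
\ge\sum_r\{\tau-\alpha_r(\tau)\}(u_r-q_\tau)
=\sum_r\{\tau-\alpha_r(\tau)\}u_r.
\]
We have $2\int_0^1\{\tau-\alpha_r(\tau)\}\,d\tau=(2r-1-N)/N$ and $\sum_r(2r-1-N)u_r=\sum_{r<s}|u_r-u_s|$. Integrating over $\tau$ and using \eqref{eq:crps} gives the claim.
\end{proof}

The second lemma uses a standard comparison between the entropy and the values of a log-concave density (see Bobkov and Madiman \cite{BM}).

\begin{lemma}\label{lem:omega}
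We have
\[
\vol\Omega\ge\frac{e^{2n+1}}{(2n+1)\sqrt{2\pi e(n+1)}}.
\]
\end{lemma}

\begin{proof}
Let $\xi\in\R^n$ have independent logistic coordinates. Each $\psi(\xi_i)$ is distributed as $-\log\{U(1-U)\}$, with $U$ uniform on $(0,1)$. Since $\E\{\log U\log(1-U)\}=2-\pi^2/6$, it has mean $2$ and variance $4-\pi^2/3<1$. Put $W=\Psi(\xi)+Z$, where $Z$ is an independent standard exponential variable. Then $\E W=2n+1$ and $\Var W\le n+1$.

With $V(t)=\vol\{\Psi\le t\}$, the density of $W$ is
\[
f(t)=\int_{\{\Psi\le t\}}e^{-\Psi(y)}e^{-(t-\Psi(y))}\,dy=e^{-t}V(t).
\]
It is log-concave by the convexity of $\Psi$ and the Brunn--Minkowski inequality. Jensen's inequality, and the fact that the Gaussian law maximises entropy at fixed variance, give
\[
\log f(2n+1)\ge\E\log f(W)\ge-\tfrac12\log\{2\pi e(n+1)\}.
\]
Hence $V(2n+1)\ge e^{2n+1}/\sqrt{2\pi e(n+1)}$.

The set $\{\Psi\le2n+1\}$ is convex and symmetric, and on it $|\one_n\cdot y|\le\Psi(y)\le2n+1$. By Brunn's theorem, the volume of its section by the hyperplane $\one_n\cdot y=t$ is a nonincreasing function of $|t|$. It follows that $\vol\Omega\ge V(2n+1)/(2n+1)$.
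\end{proof}

\subsection{Upper bound on the density}

\begin{proposition}\label{prop:upper}
For every $n\ge2$, we have $\delta^t(S_n)\le25(n+2)^2e^{-n}$.
\end{proposition}

\begin{proof}
Consider a packing by the translates $T_{n+3}+p$, $p\in X$. Suppose that $N$ points $p^1,\dots,p^N$ of $X$ lie in $\Omega+z$. Then $|\one_n\cdot(p^r-p^s)|\le2$, so Lemma \ref{lem:sep} gives $|p^r-p^s|_1\ge2n+4$ for $r\ne s$. Applying Lemma \ref{lem:check} to each coordinate of the points $p^r-z$ and summing, we obtain
\[
(N-1)(n+2)\le\frac1N\sum_{r<s}|p^r-p^s|_1
\le\sum_r\{\Psi(p^r-z)-n\}\le N(n+1).
\]
Thus $N\le n+2$. Since $\Omega$ is bounded, integration over $z$ shows that $X$ has at most $(n+2)(2R+O(1))^n/\vol\Omega$ points in $[-R,R]^n$. The density of the packing is therefore at most $(n+2)\vol T_{n+3}/\vol\Omega$.

By Stirling's inequality, $\vol T_{n+3}\le e^3n^n/n!\le e^{n+3}/\sqrt{2\pi n}$. Lemma \ref{lem:omega} now bounds the density by
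\[
e^{5/2}(n+2)(2n+1)\sqrt{1+1/n}\;e^{-n}\le2e^{5/2}(n+2)^2e^{-n},
\]
and $2e^{5/2}<25$.
\end{proof}

\section{Varying orientation model}\label{sec:varying}

Throughout this section $n\ge108$, and $S$ is the simplex of Lemma \ref{lem:rep}. The $2^n$ regular simplices $\sigma S$, $\sigma\in\{\pm1\}^n$, lie in distinct orthants, so their interiors are disjoint. They form our cluster. The thinning rule is expressed by the compact set
\begin{equation}\label{eq:E}
E=\{p-\sigma p':\ p,p'\in S,\ \beta(p')\le\beta(p),\ \sigma\in\{\pm1\}^n\}.
\end{equation}
It consists of the translations for which the translated cluster meets $S$ at a point that is at least as high on $S$ as on the other simplex. It contains $S-a_1$, so it has positive volume.

\begin{lemma}\label{lem:thin}
We have $\delta^c(S_n)\ge2^n\vol S/(e\vol E)$.
\end{lemma}

\begin{proof}
Let $J\ge2$ be an integer and define $R$ by $R^n=J\vol E$. Choose $t_1,\dots,t_J$ independently and uniformly in $[0,R]^n$. We keep the simplex $t_r+\sigma S$ if and only if
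\[
t_s-t_r\notin\sigma E\quad\text{for all }s\ne r.
\]
Since $\vol(\sigma E)/R^n=1/J$, each simplex is kept with probability at least $(1-1/J)^{J-1}\ge1/e$. Some choice of the points therefore keeps at least $2^nJ/e$ simplices.

Kept simplices with the same index $r$ have disjoint interiors. Suppose that two kept simplices $t_r+\sigma S$ and $t_s+\sigma'S$, with $r\ne s$, have a common point $t_r+\sigma p=t_s+\sigma'p'$. Exchanging their roles if necessary, we may assume that $\beta(p')\le\beta(p)$. Then
\[
t_s-t_r=\sigma(p-\sigma\sigma'p')\in\sigma E,
\]
so $t_r+\sigma S$ was not kept, a contradiction.

The kept simplices thus form a packing inside $[-1,R+1]^n$. Repeating it periodically gives a packing of $\R^n$ with density at least $2^nJ\vol S/\{e(R+2)^n\}$. Letting $J\to\infty$ completes the proof.
\end{proof}

\subsection{Computations}

It remains to estimate $\vol E$. We cover $E$ by polynomially many translates of products of two sets of the form
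\[
D_d(g,L)=\{x-\sigma(x'+g\one_d):\ x,x'\in\R^d_+,\ |x|_1+|x'|_1\le L,\ \sigma\in\{\pm1\}^d\},
\]
where $g\ge0$ and $L>0$. The parameter $g$ measures how far the members of the other cluster have drifted apart.

\begin{lemma}\label{lem:laplace}
We have
\[
\vol D_d(g,L)\le\left\{\frac{eL}{d}\left(3-e^{-2dg/L}\right)\right\}^d.
\]
\end{lemma}

\begin{proof}
Define the loss
\[
\ell(t)=\begin{cases}|t|,&t<2g,\\ t-2g,&t\ge2g.\end{cases}
\]
Note that $\ell(t)\le|t|$ for every $t$. Let $u=x-\sigma(x'+g\one_d)$ be a point of $D_d(g,L)$. If $\sigma_i=1$ then $u_i+g=x_i-x_i'$, and if $\sigma_i=-1$ then $u_i+g=x_i+x_i'+2g$. In both cases $\ell(u_i+g)\le x_i+x_i'$, and so $\sum_i\ell(u_i+g)\le L$. Consequently, for every $b>0$,
\[
\vol D_d(g,L)\le e^{bL}\left(\int_{\R}e^{-b\ell(t)}\,dt\right)^d
=e^{bL}\left(\frac1b+\frac{1-e^{-2bg}}{b}+\frac1b\right)^d.
\]
The choice $b=d/L$ gives the claim.
\end{proof}

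Set
\[
A=2.364,\qquad B=1.96,\qquad\kappa=A\left(\frac{3}{A-B}\right)^{1/36}.
\]
In Appendix \ref{app} we check that
\begin{equation}\label{eq:constants}
3-e^{-7r}\le A+Br\quad\text{for all }r\ge0,
\qquad\text{and}\qquad\kappa<\frac52.
\end{equation}

\begin{lemma}\label{lem:E}
We have $\vol E\le e^4(2n+1)^4m^2\,(2e\kappa/n)^n$.
\end{lemma}

\begin{proof}
Take $p\in S$ in the form \eqref{eq:rep}. Round $\beta$ down to a multiple $\beta_-$ of $1/(2n)$, and round $\eta$ down to a multiple $\eta_-$ of $1/(2nm)$. Absorbing the two rounding errors into $x$ and $y$, we can write
\[
p=(\tilde x+\lambda\beta_-\one_k,\ \tilde y+\eta_-\one_m),
\]
where $\tilde x$ and $\tilde y$ are nonnegative. Since $k\lambda=\theta\le7$,
\begin{align*}
|\tilde x|_1&=1-\beta_-+(\theta-1)(\beta-\beta_-)\le1-\beta_-+3/n,\\
|\tilde y|_1&\le\beta+m(\eta-\eta_-)\le\beta_-+1/n.
\end{align*}

Now let $p-\sigma p'$ be a point of $E$ as in \eqref{eq:E}, and round $p'$ in the same way. Then $\beta'_-\le\beta_-$. With
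\[
L_1=2-\beta_--\beta'_-+6/n,\qquad L_2=\beta_-+\beta'_-+2/n,
\]
the point $p-\sigma p'$ belongs to the set
\begin{equation}\label{eq:cell}
(\lambda\beta_-\one_k,\ \eta_-\one_m)+D_k(\lambda\beta'_-,L_1)\times D_m(\eta'_-,L_2).
\end{equation}
This set depends only on $(\beta_-,\beta'_-,\eta_-,\eta'_-)$, which takes at most
\[
(2n+1)^2(2nm+1)^2\le(2n+1)^4m^2
\]
values. It suffices to bound the volume of \eqref{eq:cell} by $e^4(2e\kappa/n)^n$.

The condition on the heights enters through the inequality
\[
2k\lambda\beta'_-\le14\beta'_-\le7(\beta_-+\beta'_-)\le7L_2.
\]
Together with Lemma \ref{lem:laplace} and \eqref{eq:constants}, it gives
\[
\vol D_k(\lambda\beta'_-,L_1)
\le\left\{\frac{eL_1}{k}\left(3-e^{-7L_2/L_1}\right)\right\}^k
\le\left\{\frac{e(AL_1+BL_2)}{k}\right\}^k.
\]
For the second factor, Lemma \ref{lem:laplace} gives $\vol D_m(\eta'_-,L_2)\le(3eL_2/m)^m$. By the inequality between the arithmetic and geometric means,
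\[
\left(\frac{AL_1+BL_2}{k}\right)^k\left(\frac{(A-B)L_2}{m}\right)^m
\le\left(\frac{A(L_1+L_2)}{n}\right)^n.
\]
Since $L_1+L_2=2(1+4/n)$ and $m\le n/36$, the volume of \eqref{eq:cell} is at most
\[
\left(\frac{2e}{n}\right)^nA^n\left(\frac3{A-B}\right)^m\left(1+\frac4n\right)^n
\le e^4\left(\frac{2e\kappa}{n}\right)^n,
\]
as required.
\end{proof}

\subsection{Lower bound on the density}

\begin{proposition}\label{prop:lower}
For every $n\ge108$,
\[
\delta^c(S_n)\ge\frac{\kappa^{-n}}{6n^6}\ge\frac1{6n^6}\left(\frac25\right)^n.
\]
Moreover, $\delta^c(S_n)\ge(2/5)^n$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
The inequality $n!\le e\sqrt n\,(n/e)^n$ gives $\vol S\ge e^{-1}(e/n)^n$. By Lemmas \ref{lem:thin} and \ref{lem:E},
\[
\delta^c(S_n)\ge\frac{\kappa^{-n}}{e^6(2n+1)^4m^2}.
\]
For $n\ge108$ we have $(2n+1)^4\le16.3\,n^4$ and $m^2\le n^2/1296$. As $e^6<404$, the denominator is less than $6n^6$. The remaining assertions follow from the strict inequality $\kappa<5/2$.
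\end{proof}

\begin{remark}\rm
If the factor $3-e^{-2dg/L}$ of Lemma \ref{lem:laplace} is simply replaced by $3$, the same argument gives $\delta^c(S_n)\ge3^{-n+o(n)}$. This already improves on \eqref{eq:RS}, but it stays below the bound of Proposition \ref{prop:upper}. The further saving comes from the thinning rule, which ties the drift $\lambda\beta'$ of the other cluster to the total height $\beta+\beta'$. Pairs of large total height contribute little volume, because the height is carried by only $m+1$ of the vertices.
\end{remark}

\section{Comparison of the two models}\label{sec:comp}

We say that two members of a packing have the same orientation if they are translates of each other.

\begin{corollary}\label{cor}
For $n\ge108$, put
\[
G_n=\frac{(2e/5)^n}{150\,n^6(n+2)^2}.
\]
\begin{enumerate}
\item[(i)] We have $\delta^c(S_n)\ge G_n\,\delta^t(S_n)$. In particular, $\delta^c(S_n)/\delta^t(S_n)\ge1.087^n$ for all sufficiently large $n$.
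\item[(ii)] A packing of congruent copies of $S_n$ with density at least $\varepsilon\,\delta^c(S_n)$ uses at least $\varepsilon G_n$ orientations.
\item[(iii)] For every $n\ge700$ we have $\delta^c(S_n)>3\,\delta^t(S_n)$. In these dimensions, no packing by translates of $S_n$ and $-S_n$ is optimal.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Propositions \ref{prop:upper} and \ref{prop:lower}, since $2e/5>1.087$. A packing with $M$ orientations is a union of $M$ packings by translates, so its density is at most $M\delta^t(S_n)$. Together with (i), this proves (ii). By Appendix \ref{app}, $G_n>3$ for $n\ge700$, and (iii) follows in the same way.
\end{proof}

Part (iii) contrasts with dimension three, where the record packing \cite{CEG} has only four tetrahedra in each period. By part (ii), in high dimensions a periodic packing needs exponentially many simplices in each period to come within a constant factor of the optimum. Lattice packings are a special case of packings by translates, so part (i) also holds for the lattice packing density.

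\section{Conclusion}\label{sec:concl}

We have raised the lower bound for the packing density of the regular $n$-simplex from $4^{-n+o(n)}$ to $(2/5)^n$, and we have shown that translates cannot attain this density. The ratio $\delta^c(S_n)/\delta^t(S_n)$ therefore diverges at an exponential rate. We do not claim that either of the bases $2/5$ and $1/e$ is optimal. The other question mentioned in the introduction, whether $\delta^c(S_n)$ tends to zero, remains open. Proposition \ref{prop:upper} only shows that the density tends to zero for packings with at most $C^n$ orientations, where $C<e$ is fixed.

\appendix
\section{Numerical constants}\label{app}

The tangent line to $e^{-t}$ at $t=\log(25/7)$ gives
\[
e^{-t}\ge0.28\,\{1+\log(25/7)-t\}\quad\text{for all }t.
\]
Since $\log(25/7)>1.272$, we obtain $e^{-7r}\ge0.636-1.96\,r$. This is the first assertion in \eqref{eq:constants}. For the second, $\log2.364<0.8604$ and $\log(3/0.404)<2.0052$, so that
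\[
\log\kappa<0.8604+0.0557=0.9161<0.9162<\log(5/2).
\]

Finally, $\log(2e/5)>0.0837$. Hence
\[
\log G_{700}>58.59-5.02-39.31-13.11=1.15>\log3.
\]
For $n\ge700$, the derivative of $\log G_n$ with respect to $n$ exceeds $0.0837-8/n>0$. Thus $G_n>3$ throughout this range.

\begin{thebibliography}{99}

\bibitem{Be} \textsc{Berlekamp, E.R., (1968).} \textit{Algebraic Coding Theory}. McGraw-Hill, New York.

\bibitem{Bl} \textsc{Blichfeldt, H.F., (1929).} The minimum value of quadratic forms, and the closest packing of spheres. \textit{Mathematische Annalen}, \textbf{101}, pp. 605--608.

\bibitem{BM} \textsc{Bobkov, S. and Madiman, M., (2011).} The entropy per coordinate of a random vector is highly constrained under convexity conditions. \textit{IEEE Transactions on Information Theory}, \textbf{57}, pp. 4940--4954.

\bibitem{CEG} \textsc{Chen, E.R., Engel, M. and Glotzer, S.C., (2010).} Dense crystalline dimer packings of regular tetrahedra. \textit{Discrete \& Computational Geometry}, \textbf{44}, pp. 253--280.

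\bibitem{CT} \textsc{Conway, J.H. and Torquato, S., (2006).} Packing, tiling, and covering with tetrahedra. \textit{Proceedings of the National Academy of Sciences}, \textbf{103}, pp. 10612--10617.

\bibitem{DGOV} \textsc{Dostert, M., Guzm\'an, C., de Oliveira Filho, F.M. and Vallentin, F., (2017).} New upper bounds for the density of translative packings of three-dimensional convex bodies with tetrahedral symmetry. \textit{Discrete \& Computational Geometry}, \textbf{58}, pp. 449--481.

\bibitem{FT} \textsc{Fejes T\'oth, G., (2022).} Packing and covering in higher dimensions. arXiv:2202.11358.

\bibitem{FFV} \textsc{Fejes T\'oth, G., Fodor, F. and V\'igh, V., (2015).} The packing density of the $n$-dimensional cross-polytope. arXiv:1503.04571.

\bibitem{GR} \textsc{Gneiting, T. and Ranjan, R., (2011).} Comparing density forecasts using threshold- and quantile-weighted scoring rules. \textit{Journal of Business \& Economic Statistics}, \textbf{29}, pp. 411--422.

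\bibitem{GEK} \textsc{Gravel, S., Elser, V. and Kallus, Y., (2011).} Upper bound on the packing density of regular tetrahedra and octahedra. \textit{Discrete \& Computational Geometry}, \textbf{46}, pp. 799--818.

\bibitem{H} \textsc{Hoylman, D.J., (1970).} The densest lattice packing of tetrahedra. \textit{Bulletin of the American Mathematical Society}, \textbf{76}, pp. 135--137.

\bibitem{KEG} \textsc{Kallus, Y., Elser, V. and Gravel, S., (2010).} Dense periodic packings of tetrahedra with small repeating units. \textit{Discrete \& Computational Geometry}, \textbf{44}, pp. 245--252.

\bibitem{KB} \textsc{Koenker, R. and Bassett, G., (1978).} Regression quantiles. \textit{Econometrica}, \textbf{46}, pp. 33--50.

\bibitem{KT} \textsc{Kova\v{c}evi\'c, M. and Tan, V.Y.F., (2017).} Improved bounds on Sidon sets via lattice packings of simplices. \textit{SIAM Journal on Discrete Mathematics}, \textbf{31}, pp. 2269--2278.

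\bibitem{LZ} \textsc{Lagarias, J.C. and Zong, C., (2012).} Mysteries in packing regular tetrahedra. \textit{Notices of the American Mathematical Society}, \textbf{59}, pp. 1540--1549.

\bibitem{M} \textsc{Mat\'ern, B., (1986).} \textit{Spatial Variation}, 2nd edition. Springer, Berlin.

\bibitem{PD} \textit{Polynomial-deficit upper bounds for general congruent packings of regular $d$-simplices and non-tiling polytopes}, (2026). arXiv:2612.34187.

\bibitem{RS} \textsc{Rogers, C.A. and Shephard, G.C., (1957).} The difference body of a convex body. \textit{Archiv der Mathematik}, \textbf{8}, pp. 220--233.

\bibitem{Schi} \textsc{Schildkraut, C., (2024).} Lower bounds for sphere packing in arbitrary norms. arXiv:2406.07479.

\bibitem{Schm} \textsc{Schmidt, W.M., (1963).} On the Minkowski--Hlawka theorem. \textit{Illinois Journal of Mathematics}, \textbf{7}, pp. 18--23.

\end{thebibliography}
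\end{document}
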